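\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\m}{\mathfrak m}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cH}{\mathcal H}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Prin}{Prin}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
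\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{A criterion for existence of equidimensional compactifications of semi-abelian schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Over a base of dimension greater than one, a degenerating abelian variety is usually compactified only after blowing up the base. We determine when the blow-up can be avoided. Over an excellent normal strictly local base, a generically abelian semi-abelian scheme has a tame, equivariant, equidimensional projective compactification if and only if its monodromy form is a sum of squares with effective $\Q$-Cartier coefficients. This happens if and only if its generic fibre is a quotient of the jacobian of a nodal curve over the base. Over any regular base, in any characteristic and for any discriminant, the ring of theta functions gives a canonical flat compactification. The condition fails for some abelian surface over every complete base that is not $\Q$-factorial, and it fails for the jacobian of a family of curves acquiring a quadruple point.
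\end{abstract}

\section*{Introduction}

\subsection*{Entanglement}
Let $S$ be a normal integral scheme with function field $K$, and let $G/S$ be a semi-abelian scheme whose generic fibre $A$ is an abelian variety. When $S$ has dimension one, $G$ can be enlarged in two useful ways: to the N\'eron model of $A$, and to a flat projective model on which $G$ acts. For jacobians over bases of higher dimension, Holmes \cite{Hol19} and Orecchia \cite{Ore18} found exact conditions for the first enlargement to exist. This paper treats the second, for arbitrary abelian varieties.

The difficulty is to keep the dimension of the fibres constant. One can achieve this by blowing up $S$, but then one no longer has a family over $S$.

Suppose that $S$ is excellent and strictly local, with closed point $s$. The monodromy pairing of $G$, together with a polarization, gives a quadratic form $Q$ on the period lattice $Y$, whose values are effective principal divisors on $S$. We call $G$ \emph{unentangled} if
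\[
Q(y)=\sum_j e_j(y)^2\,E_j
\]
for some linear forms $e_j\colon Y\to\Z$ and some effective $\Q$-Cartier $\Q$-divisors $E_j$. Such an expression always exists with Weil divisors $E_j$, so the requirement is that they be $\Q$-Cartier. The jacobian of a nodal curve is unentangled, with one square for each node.

In this paper models are projective over $S$. A \emph{compactification} of $G$ is a model of $A$ that contains $G$ and carries an action of $G$. It is \emph{tame} if the stabilizers on the closed fibre are of multiplicative type. Tameness is automatic in residue characteristic zero, and also when $G_s$ is a torus. A fibre is \emph{quasi-nodal} if it is geometrically reduced and has only normal crossings in codimension one.

\begin{theorem}[Theorem \ref{main}]\label{introA}
Let $S$ be excellent, normal and strictly local. The following are equivalent:
\begin{itemize}
\item[a)] $G$ is unentangled;
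\item[b)] $G$ has a tame equidimensional compactification;
\item[c)] $A$ has a tame equidimensional model on which $G$ acts;
\item[d)] some abelian variety isogenous to $A$ has a flat model over $S$ with quasi-nodal closed fibre;
\item[e)] over some finite cover of $S$, $A$ has a flat model with quasi-nodal closed fibre;
\item[f)] there is a generically smooth nodal curve $\mathcal C/S$ such that $A$ is a quotient of the jacobian of $\mathcal C_K$.
\end{itemize}
\end{theorem}

No group action is assumed in d) and e). Over a regular base every divisor is Cartier, so there is no obstruction. In that case we obtain a global and canonical result.

\begin{theorem}[Theorem \ref{regular}]\label{introB}
Let $S$ be regular, noetherian and connected, and let $\pi\colon G\to S$ be semi-abelian with abelian generic fibre $A$. Let $\cL_0$ be a rigidified line bundle on $G$ that is ample on $A$, and put $\cL=\cL_0\otimes[-1]^*\cL_0$. Then
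\[
\overline G=\Proj_S\bigoplus_{n\ge0}\pi_*\cL^n
\]
is a flat compactification of $G$. Its fibres are quasi-nodal and Gorenstein, with trivial dualizing sheaf.
\end{theorem}

No base change is made here, and the locus where $G$ degenerates may have arbitrary singularities.

Over singular bases the obstruction does occur. A complete normal strictly local base is $\Q$-factorial if and only if every $G$ over it has an equidimensional compactification (Corollary \ref{qfact}). By f), the classical fact that an abelian variety is a quotient of a jacobian extends to families over exactly the same bases.

The obstruction also occurs for jacobians. For an integral curve with a non-planar singularity, the moduli space of torsion-free sheaves of rank one has extra components \cite{KK81}, and one may hope for a better compactification. Corollary \ref{quadruple} gives a family of integral seminormal curves of genus $3$ whose generalized jacobian has no equidimensional equivariant model at all.

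\subsection*{Relation with N\'eron models and with earlier compactifications}
Alignment \cite{Hol19} and toric additivity \cite{Ore18} restrict the monodromy severely even when $S$ is regular. Non-separated N\'eron models of jacobians exist more often \cite{HMOP23}. Theorem \ref{introB} shows that flat projective models need no restriction over a regular base.

All the compactifications below rest on Mumford's construction \cite{Mum72}, as extended by Faltings and Chai \cite{FC90}. Bases of dimension one are treated by K\"unnemann \cite{Kun98}, Alexeev--Nakamura \cite{AN99} and Mitsui--Nakamura \cite{MN22}. The last of these uses Voronoi polytopes and cubical line bundles, as we do. Rozensztajn \cite{Roz06} treats a regular base with regular discriminant. Flat families attached to the second Voronoi fan are constructed in \cite{Nam76,Ale02,Ols08}; a given base maps to the corresponding moduli space only after a blow-up, in general. Orbifold compactifications over log smooth bases are studied in \cite{FM26}.

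The closest work to our construction is that of Engel, de Gaay Fortman and Schreieder \cite{EGS25a}. They carry out Mumford's construction over a complex polydisc with normal crossing discriminant, using one convex function for each branch, and we use the same device. What we add on the existence side is its range: any characteristic, any discriminant, singular bases, and a canonical global model. The main new statement is the converse, which makes the condition exact. The same authors compare the monodromy of an abelian variety with that of curves on it in \cite{EGS25b}, for a different purpose.

The word ``entangled'' comes from quantum theory, where it describes a positive tensor that is not a sum of products of positive elements \cite{Wer89}. For general cones see \cite{ALPP21}. The abelian surface in Corollary \ref{qfact} is modelled on the standard example there, which compares two orthonormal bases of a plane.

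Theorem \ref{introA} is local on $S$. We do not address gluing over singular bases, non-projective models, or equivariant models that are not tame.

\subsection*{The proof of Theorem \ref{introA}}
A decomposition of $Q$ gives, after an isogeny, a convex piecewise linear function with values in principal divisors. Mumford's construction applied to this function produces a flat model. Over a regular base, the decomposition by prime divisors recovers exactly the ring of theta functions.

Conversely, a general complete intersection curve in a flat quasi-nodal model is nodal, and its nodes decompose $Q$. To reach this situation from an equivariant model $Z$, we study the stack $[Z/G]$. It is locally a quotient by a torus, and equidimensionality forces all the associated GIT quotients to equal $S$. It follows that $Z$ becomes flat and quasi-nodal after a finite cover and normalization.

\subsection*{Outline}
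Section \ref{s1} recalls theta functions and the monodromy pairing, and describes the local models. Section \ref{s2} defines entanglement. Section \ref{s3} constructs compactifications and proves Theorem \ref{introB}. Section \ref{s4} proves the converse and ends with the two applications.

\section{Preliminaries}\label{s1}

\subsection{Bases and models}
A \emph{local base} is $S=\Spec R$, where $R$ is an excellent, normal, strictly henselian local domain that is not a field. We write $\m$, $k$, $K$ and $s$ for the maximal ideal, residue field, fraction field and closed point. A \emph{finite cover} of $S$ is its normalization in a finite extension of $K$. Finite covers of $S$ and the completion of $S$ are again local bases.

The group $\Prin(S)=K^\times/R^\times$ of principal divisors is written additively. For $D\in\Prin(S)$, let $I(D)$ be the principal fractional ideal of elements with divisor $\ge D$, and let $|D|\in\Z$ be the sum of the multiplicities of $D$.

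Throughout, $G/S$ is semi-abelian of relative dimension $g\ge1$, and $A=G_K$ is abelian. The scheme $G$ is quasi-projective over a local base \cite[XI.1.13]{Ray70}.

\begin{definition}
A \emph{model} of $A$ is an integral projective $S$-scheme $Z$ with generic fibre $A$. It is
\begin{itemize}
\item \emph{equidimensional} if all its fibres have dimension $g$;
\item \emph{equivariant} if the translation action of $A$ extends to an action of $G$;
\item a \emph{compactification} of $G$ if it is equivariant and the identity of $A$ extends to an open immersion $G\to Z$.
\end{itemize}
An equivariant model over a local base is \emph{tame} if the stabilizers of the geometric points of $Z_s$ are of multiplicative type.
\end{definition}

We do not require $G$ to be dense in every fibre of a compactification.

\begin{definition}
A scheme of finite type over a field is \emph{quasi-nodal} if, over the algebraic closure, it is reduced and, outside a closed subset of codimension at least $2$, it is smooth or \'etale locally a union of two coordinate hyperplanes in an affine space.
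\end{definition}

This property is local for the smooth topology.

\subsection{Theta functions and the monodromy pairing}\label{theta}
Assume first that $R$ is complete. The formal completion $\widehat G$ of $G$ is also the completion of the Raynaud extension
\[
0\to T\to\widetilde G\xrightarrow{\rho}B\to0,
\]
where $T$ is a split torus and $B$ is an abelian scheme. Let $X$ be the character group of $T$. Then $\widetilde G=\Spec_B\bigoplus_{\mu\in X}\cO_\mu$ for algebraically trivial line bundles $\cO_\mu$ on $B$. Let $Y$ be the character group attached in the same way to the dual of $A$. A polarization of $A$ induces an injection $\phi\colon Y\to X$ with finite cokernel.

Let $\cL_0$ be a line bundle on $G$, rigidified along the zero section and ample on $A$. It has a unique cubical structure \cite[I.2.6]{MB85}. Put $\cL=\cL_0\otimes[-1]^*\cL_0$. The map $\phi$ attached to $\cL$ is twice the one attached to $\cL_0$, so $\phi(Y)\subset2X$.

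\begin{theorem}[Mumford, Faltings--Chai {\cite[II.5--II.6]{FC90}}]\label{FC}
There exist a bilinear map $b\colon Y\times X\to\Prin(S)$ independent of $\cL$, an ample line bundle $\cM$ on $B$ such that $\cL$ and $\rho^*\cM$ agree on $\widehat G$, and an action of $Y$ on $\widetilde G_K$ by translations, lifted to $\rho^*\cM$, with the following properties. Put
\[
\cM_{n,\mu}=\cM^n\otimes\cO_\mu,\qquad V_{n,\mu}=H^0(B,\cM_{n,\mu}),\qquad a(y)=\tfrac12\,b(y,\phi y).
\]
\begin{itemize}
\item[i)] The action of $y\in Y$ covers the translation of $B$ by an $S$-point. It maps $\cM_{n,\mu}$ isomorphically onto $I\bigl(na(y)+b(y,\mu)\bigr)\,\cM_{n,\mu+n\phi y}$.
\item[ii)] For $n\ge1$, restriction to $\widehat G$ and decomposition under $T$ define a map $\theta\mapsto(\sigma_\mu\theta)_\mu$. It identifies $H^0(A,\cL^n)=H^0(G,\cL^n)\otimes K$ with the space of $Y$-invariants in $\prod_\mu(V_{n,\mu}\otimes K)$.
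\end{itemize}
\end{theorem}

For $n\ge1$ the module $V_{n,\mu}$ is finite free and commutes with base change. The map $b$ is the \emph{monodromy pairing}. We put $Q(y)=b(y,\phi y)$, and for a prime divisor $D$ we write $b_D\colon Y\times X\to\Z$ for the coefficient of $D$ in $b$. We use the following standard facts, from \cite[I.2.7, II.6, III.7--III.10]{FC90}.

\begin{itemize}
\item[(P1)] For any polarization, $b(y,\phi y')$ is symmetric, and $Q(y)$ is effective and non-zero for $y\ne0$. The values of $b$ are supported on the locus where $G$ is not abelian.
\item[(P2)] The pairing commutes with pullback to finite covers. If $G'$ is another such semi-abelian scheme, a homomorphism $h\colon A\to A'$ extends to $G\to G'$. It induces $h_*\colon Y\to Y'$ and $h^*\colon X'\to X$ with $b'(h_*y,\mu')=b(y,h^*\mu')$. The quotient $G/T[N]$ has lattices $Y$ and $NX$, and its pairing is the restriction of $b$.
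\item[(P3)] Let $G=\Pic^0_{\mathcal C/S}$ for a generically smooth nodal curve, and let $\Gamma$ be the dual graph of $\mathcal C_s$. Then $X=Y=H_1(\Gamma,\Z)$. For the principal polarization, $Q(y)=\sum_e y_e^2\,\dv(\alpha_e)$, where $uv=\alpha_e$ is the local equation at the node $e$. (See also \cite[IX.12.5]{SGA7}.)
\item[(P4)] Let $(q_{ij})$ be a symmetric $g\times g$ matrix with entries in $K^\times$, such that $\prod q_{ij}^{y_iy_j}\in\m$ for all non-zero $y\in\Z^g$. Then there is a principally polarized $G$ with $G_s=\mathbb G_m^g$ and $b=(\dv q_{ij})$.
\item[(P5)] If $G_s$ is a torus, the toric rank of $G$ at $z\in S$ is the rank of $\sum_{D\ni z}b_D$. (For (P4) and (P5) see also \cite[\S4]{Mum72}.)
\end{itemize}

If $R$ is not complete, we define $X$, $Y$ and $b$ using $\widehat R$. Since $R$ is excellent and henselian, its prime ideals remain prime in $\widehat R$. A divisor on $S$ is principal if and only if its pullback is. So by (P1) the pairing still takes values in $\Prin(S)$.

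The subgroup $T[N]\subset G$ is also defined over $R$. Indeed, the map from $T_s[N]$ to the finite part of $G[N]$ is Cartier dual to a map to a constant group, and such maps lift uniquely over a henselian ring.

\begin{lemma}\label{integral}
Let $R$ be complete. An element $\theta\in H^0(A,\cL^n)$ lies in $H^0(G,\cL^n)$ if and only if $\sigma_\mu\theta\in V_{n,\mu}$ for all $\mu$.
\end{lemma}

\begin{proof}
The condition is clearly necessary. Assume that it holds, and choose a non-zero $r\in\m$ with $r\theta\in H^0(G,\cL^n)$. All the coefficients of $r\theta$ are divisible by $r$, so $r\theta$ vanishes on $G\otimes R/(r,\m^j)$ for every $j$. By Krull's intersection theorem it vanishes on an open subscheme of $G\otimes R/r$ containing the closed fibre. This open subscheme contains the zero section. It is therefore dense in every fibre, and hence schematically dense. So $r\theta$ is divisible by $r$ on $G$.
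\end{proof}

\subsection{Toric local models}
Let $M$ be a lattice of rank $r$. We call $F\colon M\to\Prin(S)$ \emph{convex} if it is additive on each cone of some finite complete rational fan, and
\[
F(\chi)+F(\chi')\ge F(\chi+\chi')\qquad\text{for all }\chi,\chi'\in M.
\]
To such a function we attach the ring
\[
R[F]=\bigoplus_{\chi\in M}I(F(\chi))\,t^\chi\ \subset\ K[M].
\]

\begin{lemma}\label{toric}
The ring $R[F]$ is normal, and it is a finitely generated flat $R$-algebra. Its closed fibre is Cohen--Macaulay and quasi-nodal. The smooth locus of the closed fibre is a union of open free torus orbits.
\end{lemma}

\begin{proof}
The ring is free as an $R$-module, and it is finitely generated by Gordan's lemma. Each coefficient of $F$ is a maximum of finitely many linear functions. So $R[F]$ is an intersection of valuation rings with $K[M]$, and is normal.

Let $\Sigma$ consist of the domains of linearity of $|F|$ and their faces. These cones may contain lines. The values of $F$ generate a free abelian group of finite rank, which we lift to $K^\times$. This gives a basis $(u_\chi)$ of $R[F]$ such that $u_\chi u_{\chi'}=u_{\chi+\chi'}$ if $\chi$ and $\chi'$ lie in a common cone of $\Sigma$, and $u_\chi u_{\chi'}\in\m\,u_{\chi+\chi'}$ otherwise.

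The closed fibre is therefore the geometrically reduced union of the toric varieties $\Spec k[\sigma\cap M]$, for $\sigma\in\Sigma$, glued along faces. Near the orbit of a cone of codimension one it is $\Spec k[\Z^{r-1}][u,v]/(uv)$. Every orbit that is not open lies on at least two components, which gives the last assertion.

Finally, the closed fibre is also a Cartier divisor in the normal toric variety of the monoid $\{(\chi,j):j\ge|F(\chi)|\}$. It is therefore Cohen--Macaulay by \cite{Hoc72}.
\end{proof}

\section{Entanglement}\label{s2}

\subsection{Definition of unentangled scheme}
Let $S$ be a local base and fix a polarization of $A$. A bilinear map $\beta\colon Y\times X\to\Q$ is \emph{positive} if $\beta(y,\phi y')$ is symmetric and positive semi-definite. By (P1), every $b_D$ is positive.

\begin{definition}
A \emph{decomposition} of $b$ is an identity
\[
b=\beta_1D_1+\dots+\beta_lD_l,
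\]
where the $\beta_i$ are non-zero and positive, and the $D_i$ are non-zero effective principal divisors. It is \emph{integral} if the $\beta_i$ take values in $\Z$. We call $G$ \emph{unentangled} if $b$ has a decomposition, and \emph{entangled} otherwise.
\end{definition}

A positive semi-definite rational form is a combination of squares of integral linear forms with non-negative rational coefficients. So this definition agrees with the one in the introduction.

The identity $b=\sum b_DD$ shows that $G$ is unentangled if $R$ is $\Q$-factorial. If $R$ is factorial, this identity is an integral decomposition.

\begin{remark}
Suppose that $S$ is toroidal with cone $\sigma$, and that $G$ is abelian away from the boundary. The effective principal divisors supported on the boundary are the lattice points of $\sigma^\vee$. Thus $Q$ is a linear map from $\sigma$ to the cone of positive semi-definite forms on $Y_\R$. The scheme $G$ is unentangled exactly when this map factors, by rational linear maps of cones, through some $\R_{\ge0}^l$.
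\end{remark}

\subsection{Permanence properties}

\begin{lemma}\label{permanence}\mbox{}
\begin{itemize}
\item[i)] Being unentangled does not depend on the polarization.
\item[ii)] If $S'\to S$ is a finite cover, then $G$ is unentangled if and only if $G_{S'}$ is.
\item[iii)] If $A$ is a quotient of the jacobian of $\mathcal C_K$, for a generically smooth nodal curve $\mathcal C/S$, then $G$ is unentangled.
\end{itemize}
\end{lemma}

\begin{proof}
i) Let $\phi$ and $\phi'$ come from two polarizations, with quadratic forms $Q$ and $Q'$. Put $\alpha=\phi^{-1}\phi'\in\operatorname{End}(Y_\Q)$. By (P1), $\alpha$ is self-adjoint for $b(y,\phi y')$, and both $|Q|$ and $|Q'|$ are positive definite. So $\alpha$ is diagonalizable with positive real eigenvalues.

Thus $\Q[\alpha]$ is a product of totally real fields, in which $\alpha$ is totally positive. Hence $\alpha=\sum\gamma_j^2$ with $\gamma_j\in\Q[\alpha]$. The $\gamma_j$ are self-adjoint, so $Q'(y)=\sum_jQ(\gamma_jy)$. A decomposition for $Q$ therefore gives one for $Q'$.

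ii) A decomposition pulls back to $S'$. The push-forward of an effective principal divisor on $S'$ is effective and principal, being the divisor of a norm. So a decomposition over $S'$ pushes forward to a decomposition of $[K':K]\,b$.

iii) There is a homomorphism $h$ with finite kernel from $A$ to the jacobian. Polarize $A$ by pullback along $h$. Then (P2) and (P3) give $Q(y)=\sum_e(h_*y)_e^2\,\dv(\alpha_e)$.
\end{proof}

The next lemma is how we detect entanglement.

\begin{lemma}\label{rankone}
Suppose that $G$ is unentangled and that every $b_D$ has rank at most one. If $b_D\ne0$, then $D$ is a component of an effective principal divisor, all of whose components $D'$ have $b_{D'}\in\Q_{>0}\,b_D$.
\end{lemma}

\begin{proof}
Choose a decomposition, and an index $i$ such that $D$ is a component of $D_i$. For any component $D'$ of $D_i$, the form $b_{D'}-\beta_i$ is positive. As $b_{D'}$ has rank at most one, it is a positive multiple of $\beta_i$.
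\end{proof}

\section{Compactifications}\label{s3}

\subsection{The model attached to an integral decomposition}
In this subsection $R$ is complete and $\cL$ is as in Section \ref{theta}. We fix an integral decomposition $b=\sum\beta_iD_i$ for the polarization of $\cL$. Put $a_i(y)=\frac12\beta_i(y,\phi y)$, which is an integer. For $\mu\in X_\R$ and $n>0$ define
\begin{equation}\label{deff}
f_i(\mu,n)=\max_{y\in Y}\bigl(\beta_i(y,\mu)-n\,a_i(y)\bigr).
\end{equation}
The expression in brackets factors through a quotient of $Y$ on which $a_i$ is positive definite. So the maximum exists, and locally involves only finitely many linear functions. The function $f_i$ is convex, homogeneous and non-negative. It vanishes when $\mu/n$ is close to $0$.

For integral $(\mu,n)$ put
\[
F(\mu,n)=\sum_if_i(\mu,n)\,D_i\ \in\ \Prin(S).
\]
Translating the variable in \eqref{deff} by $y$ gives
\[
f_i(\mu+n\phi y,n)=f_i(\mu,n)+na_i(y)+\beta_i(y,\mu),
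\]
and hence
\begin{equation}\label{periodic}
F(\mu+n\phi y,n)=F(\mu,n)+na(y)+b(y,\mu).
\end{equation}
Let $\Lambda_0=R$, and for $n\ge1$ let
\[
\Lambda_n=\{\theta\in H^0(A,\cL^n):\ \sigma_\mu\theta\in I(F(\mu,n))\,V_{n,\mu}\text{ for all }\mu\}.
\]
By Theorem \ref{FC} and \eqref{periodic}, $\Lambda_n$ is isomorphic to the sum of the modules $I(F(\mu,n))V_{n,\mu}$ over representatives of $X/n\phi Y$. So it is finite free and spans $H^0(A,\cL^n)$. Since $F\ge0$, Lemma \ref{integral} gives $\Lambda_n\subset H^0(G,\cL^n)$.

\begin{proposition}\label{construction}
There are an integer $d\ge1$, a flat compactification $Z$ of $G$, and an ample line bundle $\cH$ on $Z$ extending $\cL^d|_A$, such that $H^0(Z,\cH^n)=\Lambda_{dn}$ for $n\ge1$. The closed fibre $Z_s$ is Cohen--Macaulay and quasi-nodal. Its stabilizers lie in $T_s$, and its smooth locus is a union of open free orbits.
\end{proposition}

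\begin{proof}
\emph{Step 1: an infinite model.} The function $\sum_if_i(\,\cdot\,,1)$ on $X_\R$ differs from a positive definite quadratic form by a $\phi Y$-periodic function. Its domains of linearity and their faces are therefore bounded rational polytopes, which we call cells. The group $Y$ permutes the cells freely, with finitely many orbits. Let $d$ be a common denominator of the vertices. Define
\[
P=\Proj_B\Bigl(\cO_B\oplus\bigoplus_{n\ge1,\ \mu\in X}I(F(\mu,n))\,\cM_{n,\mu}\Bigr).
\]
By Theorem \ref{FC} i) and \eqref{periodic}, $Y$ acts on the graded algebra. So it acts on $P$ and on the sheaves $\cO(n)$.

For $p\in X_\Q$, let $U_p\subset P$ be the open subscheme where the summands of degree $(jp,j)$ do not vanish. For $j$ large and divisible, the difference
\[
F_p(\chi)=F(jp+\chi,j)-F(jp,j)
\]
is independent of $j$. It is a convex function on $X$, and
\begin{equation}\label{chart}
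U_p=\Spec_B\bigoplus_{\chi\in X}I(F_p(\chi))\,\cO_\chi=\widetilde G\times^T\Spec R[F_p].
\end{equation}
If $p$ is interior to a cell with vertex $v$, then $U_p\subset U_v$. So the $U_v$, with $v$ a vertex, cover $P$, and $\cO(d)$ is invertible.

By \eqref{chart} and Lemma \ref{toric}, $P$ is flat and locally of finite type over $S$. Its closed fibre has the local properties claimed for $Z_s$. The group $\widetilde G$ acts on $P$. This action commutes with that of $Y$, because both act by translations on $P_K=\widetilde G_K$. Since $F$ vanishes for $\mu/n$ near $0$, we have $U_0=\widetilde G$ and $\cO(d)|_{U_0}=\rho^*\cM^d$.

As in Lemma \ref{toric}, the closed fibre of $P$ is the reduced union of the toric bundles
\[
P_\sigma=\Proj_{B_k}\bigoplus_{\mu\in n\sigma}\cM_{n,\mu}\otimes k,
\]
one for each cell $\sigma$, with $P_\sigma\cap P_\tau=P_{\sigma\cap\tau}$. Its $\widetilde G_s$-orbits correspond to the cells. The bundle $\cO(d)$ is ample on each $P_\sigma$, since the $\cM_{n,\mu}$ are ample for $n\ge1$.

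\emph{Step 2: sections.} Put $R_j=R/\m^{j+1}$ and $P^{(j)}=P\otimes R_j$. We claim that for every positive multiple $n$ of $d$,
\begin{equation}\label{sections}
H^0(P^{(j)},\cO(n))=\prod_{\mu\in X}I(F(\mu,n))\,V_{n,\mu}\otimes R_j.
\end{equation}
On $U_v$, the sections in the factor indexed by $\mu$ are divisible by an equation of
\[
F(\mu,n)-F(nv,n)-F_v(\mu-nv)=\sum_ic_i(\mu)D_i.
\]
Here the $c_i(\mu)$ are non-negative integers whose sum grows quadratically in $\mu$. So almost all factors restrict to zero on $U_v\otimes R_j$, and there is a natural map from right to left in \eqref{sections}. Sections over each $U_v\otimes R_j$ decompose under $T$. It therefore suffices to prove that this map is bijective in each weight $\mu$.

Suppose that $j=0$, and let $\tau$ be the smallest cell containing $\mu/n$. A section of weight $\mu$ vanishes on $P_\sigma$ unless $\sigma\supset\tau$. If $\sigma\supset\tau$, the sections of weight $\mu$ on $P_\sigma$ and on $P_\tau$ are both $V_{n,\mu}\otimes k$, and restriction identifies them. As $P^{(0)}$ is reduced, a section of weight $\mu$ is determined by its restriction to $P_\tau$. This proves the claim for $j=0$. The general case follows by induction on $j$, from flatness and the five lemma.

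The group $Y$ permutes the factors in \eqref{sections} freely. Hence
\begin{equation}\label{invariants}
H^0(P^{(j)},\cO(n))^Y=\Lambda_n\otimes R_j.
\end{equation}

\emph{Step 3: the quotient.} We follow \cite[\S3]{Mum72}. In the closed fibre, $U_v$ meets $U_w$ only if $v$ and $w$ lie in a common cell. Choose $Y'\subset Y$ of finite index such that, for all vertices $v$ and $w$, at most one $Y'$-translate of $U_v$ meets $U_w$ there.

Gluing the charts gives a separated scheme $P^{(j)}/Y'$ of finite type over $R_j$. Its irreducible components are copies of the $P_\sigma$. So it is proper, and $\cO(d)$ descends to an ample line bundle on it. The finite group $Y/Y'$ acts freely on it, since it acts freely on the set of orbits. Thus $Z^{(j)}=P^{(j)}/Y$ is flat and projective over $R_j$, the map $P^{(j)}\to Z^{(j)}$ is \'etale, and $\cO(d)$ descends to an ample line bundle on $Z^{(j)}$.

By Grothendieck's existence theorem, these pairs are the reductions of a flat projective $S$-scheme $Z$ with an ample line bundle $\cH$. By \eqref{invariants}, $H^0(Z,\cH^n)=\Lambda_{dn}$. The restriction of $\theta\in\Lambda_{dn}$ to $\widehat U_0=\widehat G$ is its Fourier series, so these identifications respect products. Hence $Z_K=\Proj\bigoplus_n H^0(A,\cL^{dn})=A$, and $Z$ is integral by flatness.

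Each $G\otimes R_j$ acts on $Z^{(j)}$. Every orbit in $P^{(0)}$ maps isomorphically onto its image in $Z_s$, so $Z_s$ has the stated properties.

\emph{Step 4: the action of $G$.} For $n$ large, the sections in $\Lambda_{dn}$ generate $\cL^{dn}$ along $G_s$. They define a morphism $\iota$ from a neighbourhood of $G_s$ in $G$ to $Z$. It is generically the identity of $A$, and its completion is the equivariant open immersion $\widehat U_0\to\widehat Z$.

Let $O\cong R[[x_1,\dots,x_g]]$ be the completed local ring of $G$ at the origin $0_s$ of $G_s$. Let $\gamma\in G(O)$ be the tautological point. Its reductions act compatibly on the reductions of $Z_O$, and so define an automorphism $\alpha$ of $Z_O$. The morphisms $x\mapsto\alpha(\iota x)$ and $x\mapsto\iota(x+\gamma)$ agree modulo every power of the maximal ideal of $O$. By Krull's theorem they agree on a non-empty open subset of the integral scheme $G_O$. So $\alpha$ is translation by $\gamma$ over the fraction field of $O$.

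Translation defines a rational map $\tau$ from $G$ to the separated $S$-scheme $\Aut_{Z/S}$. We have just seen that $\tau$ becomes a morphism on $\Spec O$. By faithfully flat descent it is defined at $0_s$, hence on an open set $W$ containing the zero section. The sum map $W\times_SW\to G$ is smooth and surjective, and its composite with $\tau$ is the morphism $(w,w')\mapsto\tau(w)\tau(w')$. By descent again, $\tau$ is defined everywhere. So $G$ acts on $Z$. Near the origin this action induces the formal action of Step 3, so it does so everywhere.

The orbit map $G\to Z$ of the section $\iota(0)$ extends $\iota$. It is \'etale at $0_s$, hence along the zero section, hence everywhere by equivariance. It is separated, and it is an isomorphism on generic fibres. So it is an open immersion.
\end{proof}

\subsection{Compactifications over a local base}

\begin{proposition}\label{existence}
Let $S$ be a local base and let $G$ be unentangled.
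\begin{itemize}
\item[i)] For some $N\ge1$, the scheme $G/T[N]$ has a flat compactification over $S$ with quasi-nodal closed fibre.
\item[ii)] The scheme $G$ has such a compactification over some finite cover of $S$.
\item[iii)] The scheme $G$ has a tame equidimensional compactification over $S$.
\end{itemize}
\end{proposition}

\begin{proof}
Choose $\cL$ as in Section \ref{theta}. By Lemma \ref{permanence} i), there is a decomposition $b=\sum\beta_iD_i$ for its polarization.

Suppose first that the decomposition is integral. Proposition \ref{construction} gives a flat projective scheme over $\widehat R$, an action of $G$ on it, and an equivariant open immersion of $G$. These data are defined over a finitely generated $R$-subalgebra of $\widehat R$. By Artin approximation \cite{Pop86} we obtain such data $Z$ over $R$, with the same reduction modulo $\m$. As $H^0(Z_s,\cO)=k$, the fibre $Z_K$ is connected. It contains the proper open subscheme $A$, so it equals $A$. Thus $Z$ is a flat compactification of $G$ with quasi-nodal closed fibre, and its stabilizers on $Z_s$ lie in $T_s$.

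In general choose $N$ such that all the $N\beta_i$ are integral. Let $G'=G/T[N]$. Multiplication by $N$ factors through a homomorphism $G'\to G$, along which we pull back $\cL$. The resulting map $Y\to NX$ is $N^2\phi$. By (P2), the restrictions of the $\beta_i$ to $Y\times NX$ give an integral decomposition for $G'$. This proves i).

For ii), adjoin $N$-th roots of equations of the $D_i$. Then $b=\sum(N\beta_i)(D_i/N)$ is an integral decomposition.

For iii), let $Z'$ be the compactification of $G'$ found above, and let $Z$ be its normalization in the function field of $A$. Then $Z\to Z'$ is finite, so $Z$ is projective and equidimensional. The preimage of $G'$ is $G$. The scheme $G\times_SZ$ is normal, so the map $G\times_SZ\to Z'$ given by the action of $G'$ lifts to an action on $Z$. A stabilizer on $Z_s$ maps into $T_s/T_s[N]$, so it lies in $T_s$.
\end{proof}

\subsection{The canonical compactification over a regular base}

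\begin{theorem}\label{regular}
Let $S$ be regular, noetherian and connected, and let $\pi\colon G\to S$ be semi-abelian with abelian generic fibre $A$. Let $\cL_0$ be a rigidified line bundle on $G$ that is ample on $A$, and put $\cL=\cL_0\otimes[-1]^*\cL_0$.
\begin{itemize}
\item[i)] The sheaves $\pi_*\cL^n$ are vector bundles, and the algebra $\mathcal R=\bigoplus_{n\ge0}\pi_*\cL^n$ is finitely generated.
\item[ii)] The scheme $\overline G=\Proj_S\mathcal R$ is a flat compactification of $G$ with quasi-nodal fibres.
\item[iii)] The morphism $\overline G\to S$ is Gorenstein, and $\omega_{\overline G/S}$ is the pullback of $\det\Lie(G)^\vee$.
\end{itemize}
\end{theorem}

\begin{proof}
Let $s\in S$ be a point other than the generic point, and let $R$ be the completed strict henselization at $s$. This ring is factorial, so $b=\sum_Db_DD$ is an integral decomposition. Let $f_D$ be the functions \eqref{deff} attached to it.

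By Lemma \ref{integral} and Theorem \ref{FC}, a section $\theta$ on the generic fibre lies in $H^0(G_R,\cL^n)$ if and only if
\[
\ord_D(\sigma_\mu\theta)+\tfrac n2\,b_D(y,\phi y)+b_D(y,\mu)\ge0\qquad\text{for all }D,\ \mu,\ y.
\]
Replacing $y$ by $-y$, this says that $\ord_D(\sigma_\mu\theta)\ge f_D(\mu,n)$ for all $D$ and $\mu$. Hence
\[
\pi_*\cL^n\otimes R=H^0(G_R,\cL^n)=\Lambda_n.
\]
Let $d$ be as in Proposition \ref{construction}, and let $\mathcal R^{(d)}$ be the Veronese subalgebra. By that proposition and faithfully flat descent, the stalks $(\pi_*\cL^n)_s$ are finite free and $\mathcal R^{(d)}_s$ is finitely generated. Moreover $\Proj\mathcal R^{(d)}_s$ is a flat compactification of $G$ over $\cO_{S,s}$, with section ring $\mathcal R^{(d)}_s$.

Spread this out to a flat compactification $h\colon Z\to V$ over an affine neighbourhood $V$ of $s$, with an ample line bundle $\cH$ restricting to $\cL^d$ on $G_V$. Shrink $V$ so that every component of the non-abelian locus contains $s$. The inclusion $h_*\cH^n\subset\pi_*\cL^{dn}$ is an equality over the abelian locus, where $Z=G$. It is also an equality at all generizations of $s$. So it is an equality in codimension one. The first sheaf is reflexive, because $h$ is flat, and the second is torsion-free. So they are equal, and $\mathcal R^{(d)}$ is finitely generated over $V$.

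For $0<i<d$, multiplication by a non-zero section of degree $d-i$ embeds the module $\bigoplus_n\pi_*\cL^{dn+i}$ in $\mathcal R^{(d)}$. Hence $\mathcal R$ is finite over $\mathcal R^{(d)}$ on $V$. As $s$ was arbitrary, this proves i) and ii).

The fibres of $\overline G$ are reduced and Cohen--Macaulay, and the generic fibre is smooth. So $\overline G$ is Cohen--Macaulay, and it is smooth over $S$ outside codimension two. The smooth locus of each fibre consists of open free orbits. On the smooth locus, the action therefore identifies the relative tangent bundle with the pullback of $\Lie(G)$. Since $\omega_{\overline G/S}$ satisfies Serre's condition $S_2$, part iii) follows.
\end{proof}

\begin{remark}
Over a regular base, every rigidified line bundle on $A$ extends uniquely to a rigidified line bundle on $G$. So $\cL_0$ always exists, and $\overline G$ depends only on the ray spanned by the polarization. The algebra $\mathcal R$ commutes with flat base change. The construction therefore applies over regular Deligne--Mumford stacks, for instance over the smooth toroidal compactifications of $\mathcal A_g$ over $\Z$.
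\end{remark}

\section{Entanglement as the obstruction to compactification}\label{s4}

In this section $S$ is a local base.

\subsection{Quasi-nodal models and nodal curves}

\begin{lemma}\label{curve}
Let $A'$ be an abelian variety of dimension $g\ge1$ over $K$, with a flat model $Z$ whose closed fibre is quasi-nodal. Then there is a generically smooth nodal curve $\mathcal C\subset Z$ over $S$ such that the jacobian of $\mathcal C_K$ surjects onto $A'$.
\end{lemma}

\begin{proof}
Embed $Z$ in a projective space over $R$. The field $k$ is infinite. By Bertini's theorem there are $g-1$ linear forms over $k$ whose common zero locus misses the exceptional subset of codimension two in $Z_s$, and is transversal to the smooth locus and to the double locus. They cut out a nodal curve in $Z_s$, and they form a regular sequence along it.

Any lift of these forms to $R$ therefore cuts out a flat curve $\mathcal C/S$ with nodal fibres. Since $\m$ is infinite, the lifts are Zariski dense among all tuples of forms over $K$. So we can choose one with $\mathcal C_K$ smooth and geometrically connected. The other fibres are then geometrically connected too.

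Suppose that the image of the jacobian is an abelian subvariety $A_1\ne A'$. Then $A'\to A'/A_1$ contracts $\mathcal C_K$. The pullback of an effective ample divisor is thus a non-zero effective divisor of degree $0$ on $\mathcal C_K$. This is impossible, since $\mathcal C_K$ is a complete intersection of ample divisors.
\end{proof}

\subsection{The structure of equivariant models}

\begin{lemma}\label{affine}
The stabilizers of an equivariant model $Z$ are affine. The model is tame if $\operatorname{char}k=0$ or if $G_s$ is a torus.
\end{lemma}

\begin{proof}
Let $x$ be a geometric point of $Z$ over $z\in S$, with stabilizer $\Gamma$. We may replace $S$ by its strict henselization at $z$. The group $\Gamma$ acts linearly on the rings of the infinitesimal neighbourhoods of $x$ in its fibre. The kernels of these actions stabilize at a subgroup $\Gamma_1$, and $\Gamma/\Gamma_1$ is affine. It suffices to show that $\Gamma_1$ is finite.

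If it is not, it contains a point of prime order $\ell$ invertible on $S$. This point lifts to a section $c\in G(S)$ of order $\ell$. The section $c$ acts trivially on a non-empty open subscheme of $Z_z$. At a point $\xi$ of this subscheme, $1-\frac1\ell\sum_{i=0}^{\ell-1}c^i$ is an $\cO_S$-linear idempotent operator on $\cO_{Z,\xi}$ with image in $\m_z\cO_{Z,\xi}$. Its image then lies in every power of this ideal, so it is zero. Thus $c$ acts trivially on the function field of $A$, which is absurd.

For the last assertion, an affine subgroup of a semi-abelian variety in characteristic zero is of multiplicative type. So is any subgroup of a torus.
\end{proof}

The next lemma is where equidimensionality produces $\Q$-Cartier divisors.

\begin{lemma}\label{git}
Let $M$ be a lattice of rank $r$, and let $E=\bigoplus J_\chi t^\chi\subset K[M]$ be a finitely generated graded $R$-algebra with $E\otimes K=K[M]$. Suppose that $E\otimes k$ is non-zero and has dimension at most $r$. Then for every sufficiently large finite cover $\Spec R'$, the normalization of $E\cdot R'$ is $R'[F]$ for a convex function $F$.
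\end{lemma}

\begin{proof}
For $\chi\in M$ put $S_\chi=\Proj\bigoplus_{n\ge0}J_{n\chi}$. It is projective and birational over $S_0=\Spec J_0$, so its fibre over $s$ is non-empty.

The scheme $S_\chi$ is the GIT quotient of the open set of $\chi$-semistable points of $\Spec E$. The quotient map is surjective, and its generic fibre has dimension $r$. So all its fibres have dimension at least $r$. By the hypothesis on $E\otimes k$, the fibre of $S_\chi$ over $s$ is finite. Now $S_\chi$ is integral, separated and birational over the normal henselian scheme $S$. Zariski's main theorem gives $S_\chi=S$.

In particular $J_0=R$. For $n$ sufficiently divisible, $S_\chi$ is the blow-up of the fractional ideal $J_{n\chi}$, so this ideal is principal. Define $F(\chi)\in\Prin(S)\otimes\Q$ by $J_{n\chi}=I(nF(\chi))$.

Let $c_1t^{\chi_1},\dots,c_lt^{\chi_l}$ generate $E$. The coefficient of a prime divisor $D$ in $F(\chi)$ is
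\[
\min\Bigl\{\sum_i\lambda_i\ord_D(c_i):\ \lambda_i\in\Q_{\ge0},\ \sum_i\lambda_i\chi_i=\chi\Bigr\}.
\]
This is a convex, rational piecewise linear function of $\chi$, and it is zero for almost all $D$. So the values of $F$ generate a finitely generated subgroup of $\Prin(S)\otimes\Q$. After extracting finitely many roots they all become principal, and $F$ becomes convex in the sense of Section \ref{s1}.

The normal ring $R'[F]$ then contains $E\cdot R'$, and each of its monomials has a power in $E\cdot R'$. So it is the normalization.
\end{proof}

We use the following case of the local structure theorem for algebraic stacks.

\begin{theorem}[{\cite[Theorems 1.4--1.6]{AHHR24}}]\label{AHHR}
Let $\cZ$ be a quasi-separated algebraic stack of finite type over $S$, with separated diagonal and affine stabilizers. Let $x$ be a closed point whose residual gerbe is the classifying stack of a group of multiplicative type. Then there is a representable \'etale morphism $[\Spec E/\Gamma]\to\cZ$ whose image contains $x$. Here $E$ is a finitely generated $R$-algebra. The group scheme $\Gamma$ is defined over the ring of invariants, and is an extension of a finite \'etale group by a group of multiplicative type.
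\end{theorem}

\begin{proposition}\label{structure}
Let $Z$ be a tame equidimensional equivariant model of $A$. Then there is a finite cover $S'$ such that the normalization $Z'$ of the closure of $A_{K'}$ in $Z_{S'}$ is flat over $S'$, with quasi-nodal closed fibre.
\end{proposition}

\begin{proof}
The stack $\cZ=[Z/G]$ has generic fibre $\Spec K$. Its diagonal is separated, and its stabilizers are affine by Lemma \ref{affine}. The residual gerbe at a closed point of $\cZ_s$ is banded by a group of multiplicative type over a separably closed field. Such a gerbe is neutral, because the Brauer group of the field vanishes. So finitely many charts $\cW=[\Spec E/\Gamma]$ as in Theorem \ref{AHHR} cover $\cZ_s$.

Fix one chart. After \'etale localization of the ring of invariants, $\Gamma$ contains a split torus $T_1$ with $\Gamma/T_1$ finite and flat. Let $M$ be the character group of $T_1$, and $r$ its rank. The map
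\[
\cW_1=[\Spec E/T_1]\longrightarrow\cW
\]
is representable, finite and faithfully flat. The generic fibres of $\cW$ and $\cW_1$ are finite $K$-schemes.

The space $\Spec E\times_\cZ Z$ is a $G$-torsor over $\Spec E$, and it has relative dimension $r$ over $Z$. Since $\dim Z_s=g$, we get $\dim(E\otimes k)\le r$.

For a finite cover $S'$, let a prime denote base change to $S'$ followed by normalization of the reduced closure of the generic fibre. Then $\cZ'=[Z'/G_{S'}]$, and $\cW'=\cW\times_\cZ\cZ'$ is \'etale over $\cZ'$.

Take $K'$ so large that the reduced generic fibres of $\cW$ and $\cW_1$ become finite sets of $K'$-points. Each component of $\cW_1'$ is then finite and birational over a component of the normal stack $\cW'$, so it is isomorphic to that component. Every component of $\cW'$ arises in this way.

Torsors under $T_1$ over $K'$ are trivial. So each of these components has the form $[\Spec E'/T_1]$, where $E'\subset K'[M]$ is graded, finite over $E\otimes R'$, and satisfies $E'\otimes K'=K'[M]$. Lemma \ref{git} applies to those with non-empty closed fibre. After enlarging $S'$, once for all the charts, each such $E'$ is of the form $R'[F]$.

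Thus, near every point of its closed fibre, $Z'$ shares a smooth neighbourhood with some $\Spec R'[F]$. By Lemma \ref{toric}, the closed fibre is quasi-nodal and $Z'$ is flat along it. As $Z'$ is proper over a local scheme, it is flat everywhere.
\end{proof}

\subsection{The criterion}

\begin{theorem}\label{main}
Let $S$ be a local base, and let $G/S$ be semi-abelian with abelian generic fibre $A$. The following are equivalent:
\begin{itemize}
\item[a)] $G$ is unentangled;
\item[b)] $G$ has a tame equidimensional compactification;
\item[c)] $A$ has a tame equidimensional equivariant model;
\item[d)] some abelian variety isogenous to $A$ has a flat model over $S$ with quasi-nodal closed fibre;
\item[e)] over some finite cover of $S$, $A$ has a flat model with quasi-nodal closed fibre;
\item[f)] there is a generically smooth nodal curve $\mathcal C/S$ such that $A$ is a quotient of the jacobian of $\mathcal C_K$.
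\end{itemize}
If $\operatorname{char}k=0$ or $G_s$ is a torus, the word ``tame'' may be omitted.
\end{theorem}

\begin{proof}
By Proposition \ref{existence}, a) implies b) and d). Clearly b) implies c), and c) implies e) by Proposition \ref{structure}. Lemma \ref{curve} shows that d) implies f), and Lemma \ref{permanence} iii) shows that f) implies a).

If e) holds over $S'$, the last two implications show that $G_{S'}$ is unentangled. Then a) follows from Lemma \ref{permanence} ii). The final sentence follows from Lemma \ref{affine}.
\end{proof}

\subsection{Entangled abelian surfaces and jacobians}

\begin{corollary}\label{qfact}
For a complete local base $S$, the following are equivalent:
\begin{itemize}
\item[i)] $S$ is $\Q$-factorial;
\item[ii)] every semi-abelian scheme over $S$ with abelian generic fibre has an equidimensional compactification;
\item[iii)] the generic fibre of every such scheme is a quotient of the jacobian of $\mathcal C_K$, for some generically smooth nodal curve $\mathcal C/S$.
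\end{itemize}
In ii) and iii) it suffices to consider principally polarized abelian surfaces.
\end{corollary}

\begin{proof}
By Theorem \ref{main}, i) implies ii) and iii). For the converses, let $D$ be a prime divisor that is not $\Q$-Cartier. It suffices to construct an entangled, principally polarized $G$ with $G_s=\mathbb G_m^2$.

In a Krull domain one can prescribe the orders of an element at finitely many prime divisors. So we can choose $u_1,u_2,u_3\in R$ in turn with
\[
\dv u_1=D+E_1,\qquad\dv u_2=D+E_2,\qquad\dv u_3=E_1+E_3,
\]
where $D,E_1,E_2,E_3$ are effective and no two of them share a component. None of the $E_i$ is zero, since none is principal. Put
\[
q_{11}=u_1u_2,\qquad q_{12}=q_{21}=u_1/u_2,\qquad q_{22}=u_3^2u_2/u_1.
\]
The divisor of $\prod q_{ij}^{y_iy_j}$ is
\[
2y_1^2\,D+(y_1+y_2)^2E_1+(y_1-y_2)^2E_2+2y_2^2\,E_3,
\]
which is effective and non-zero for $y\ne0$. So (P4) gives a $G$ with this quadratic form.

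Every $b_{D'}$ has rank at most one, and $D$ is the only prime divisor whose form is a positive multiple of $y_1^2$. If $G$ were unentangled, Lemma \ref{rankone} would make $D$ a $\Q$-Cartier divisor. So $G$ is entangled.
\end{proof}

\begin{corollary}\label{quadruple}
Let $S$ be the completion at the vertex of the cone over the Segre embedding of $\mathbb P^1\times\mathbb P^3$, over $\C$. There is a flat projective family $\mathcal C/S$ of integral seminormal curves of arithmetic genus $3$, with smooth generic fibre, such that $G=\Pic^0_{\mathcal C/S}$ is entangled. Hence the jacobian of $\mathcal C_K$ has no equidimensional $G$-equivariant model over $S$, or over any finite cover of $S$.
\end{corollary}

\begin{proof}
We first write down the classical smoothing of the four coordinate axes in $\mathbb A^4$. Let $p_1,\dots,p_4,\eta_1,\dots,\eta_4$ be variables. Put $p_{ij}=p_i-p_j$ and
\[
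\xi_1=p_{12}p_{34},\qquad\xi_2=p_{13}p_{42},\qquad\xi_3=p_{14}p_{23},
\]
so that $\xi_1+\xi_2+\xi_3=0$. The ring $R_0=\C[\xi_a\eta_j]$ is the coordinate ring of the cone. Consider the parametrized curve
\[
x_j=\frac{\eta_j\prod_{i\ne j}p_{ij}}{t-p_j}+\kappa_j\qquad(j=1,\dots,4).
\]
For $i\ne j$ let $c_{ij}$ be the value of $x_j$ at $t=p_i$. Choose the constants $\kappa_j$ so that $c_{j+1,j}=0$, with indices modulo $4$. For $\{i,j,m,n\}=\{1,2,3,4\}$, direct computation gives
\begin{align}
c_{ij}-c_{mj}&=\eta_j\,p_{mi}p_{nj},\label{cij}\\
(x_i-c_{ji})(x_j-c_{ij})&=\eta_i\eta_j\,(p_{mi}p_{nj})(p_{ni}p_{mj}).\label{axes}
\end{align}
So the six equations \eqref{axes} have coefficients in $R_0$.

The ring they define is spanned over $R_0$ by $1$ and the powers of the $x_j$. These elements are linearly independent on the parametrized curve, so they form a basis. Homogenizing gives a flat projective family, smooth at infinity, whose fibre over the vertex is the union of four concurrent lines spanning $\mathbb P^4$. Over $S$ all its geometric fibres are therefore reduced and connected of arithmetic genus zero, and hence seminormal.

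Let $H_j=\{\eta_j=0\}$ and $H'_a=\{\xi_a=0\}$. These are seven prime divisors of $S$. Away from the $H'_a$, a fibre contains the parametrized curve, which is smooth. For each $j$ with $\eta_j=0$ it also contains the line parallel to the $x_j$-axis through the point $t=p_j$. The basis above remains independent on this union, so the union is the whole fibre. The fibre thus has one node for each vanishing $\eta_j$, and no other singularity.

At the generic point of $H'_1$, the equations \eqref{axes} for $\{1,2\}$ and $\{3,4\}$ define a product of two smooth conics. By \eqref{cij}, the other four equations generate the product of the ideals of two points, one in each plane. So the fibre has at most one singular point, a node. The same holds for $H'_2$ and $H'_3$.

Now let $C$ be the curve obtained from $\mathbb P^1$ by gluing four points into a singularity isomorphic to the four axes. Deformations of the singularities of a reduced projective curve extend to deformations of the curve, since the obstructions lie in an $H^2$. We obtain a projective deformation $\mathcal C/S$ of $C$, whose fibres have the same singularities as those above. The fibres are geometrically integral and seminormal, so $G$ is semi-abelian, and $G_s=\mathbb G_m^3$. Where the fibre is nodal, the toric rank of $G$ is the number of nodes.

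By (P5), $b_D$ has rank one for $D=H_j$, rank at most one for $D=H'_a$, and is zero otherwise. The generic point of $H_i\cap H_j$ lies on no other of the seven divisors, and the toric rank there is $2$. So no two of the forms $b_{H_j}$ are proportional.

No non-zero effective principal divisor is supported on $H_1\cup\dots\cup H_4$. Indeed, such a divisor would meet the two-dimensional cone over $\mathbb P^1\times\{(1:1:1:1)\}$ only in the vertex, contrary to Krull's principal ideal theorem.

If $G$ were unentangled, Lemma \ref{rankone} would therefore make each of the four forms $b_{H_j}$ a positive multiple of one of the three forms $b_{H'_a}$. Two of the $b_{H_j}$ would then be proportional, a contradiction. The last assertion follows from Lemma \ref{permanence} ii) and Theorem \ref{main}.
\end{proof}

\end{document}
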